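# Gaussian phase retrieval has a hard phase if LWE is hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lattice reduction solves noiseless Gaussian phase retrieval in dimension $d$ from $d+1$ samples. Under the Learning With Errors (LWE) assumption, we prove that no efficient algorithm can do this with inverse-polynomial noise. Even with $d+\Theta(d/\log d)$ samples, at noise levels where least squares is consistent, every efficient estimator has error bounded away from zero. Near the threshold, we bound the squared correlation of every efficient estimator by the fixed point $q_*\approx0.48$ of approximate message passing, up to an arbitrarily small constant. The same reduction proves hardness of sparse linear regression with i.i.d. Gaussian design in the identifiable regime. The main idea is to run the complementary sketch of Gao and Wang backwards.

## 1. The problem and previous results

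In real Gaussian phase retrieval we observe $X$ and
$$y=|X\beta|+\sigma w. \tag{1}$$
Here $X\in\mathbb R^{n\times d}$ and $w\in\mathbb R^n$ are standard Gaussian, $\beta$ is uniform on the unit sphere, and all three are independent. Estimators are unit vectors, and $\operatorname{dist}(\hat\beta,\beta)=\min_\pm\|\hat\beta\pm\beta\|$.

As the noise vanishes, recovery becomes statistically possible at $n/d=1$. Approximate message passing (AMP) needs $n/d\approx1.13$, and the interval between is called the *hard phase* [1]. AMP is conjectured to be optimal among efficient algorithms; see [2]. Yet the LLL algorithm succeeds with $d+1$ samples when the noise is zero [3] or at most $\exp(-\tilde O(d^3))$ [4].

**Question.** Does a computationally hard phase exist when the noise is inverse polynomial, or can the lattice algorithms be made robust?

Song, Zadik and Bruna [4] raise the noise tolerance of their phase retrieval algorithm as an open question. They also ask for cryptographic hardness of a generalized linear model with a non-periodic activation. Optimality of AMP among efficient procedures is listed as an open direction in the 2026 survey [5, §2.5].

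The strongest previous results I know are the following.

- **Restricted algorithms.** AMP is optimal among general first-order methods [6], and among low-degree polynomials in related models [7, 8]. These classes do not capture LLL.
- **Other activations or priors.** Lattice-based hardness is known for periodic activations of frequency at least $2\sqrt d$ [4]. Reductions from variants of planted clique treat *sparse* phase retrieval [9, 10]. Neither covers (1).
- **Sparse regression.** Gupte, Vafa and Vaikuntanathan [11] prove lattice-based hardness for singular designs in the identifiable regime, and for essentially isotropic designs in the unidentifiable regime. They ask for a more robust hard distribution in the identifiable regime. The reduction of [12] uses correlated designs. For i.i.d. Gaussian design, the evidence has come from restricted models such as the overlap gap property [13].

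## 2. Results

Logarithms are natural. "Efficient" means computable by randomized circuits of polynomial size, and "whp" means with probability $1-o(1)$. As usual for continuous lattice reductions, real numbers are represented with polynomially many bits, and we suppress exponentially small rounding errors.

**LWE.** Given $\ell$ and $\alpha$, put $p=\lceil\ell/\alpha\rceil$ and draw $t$ uniformly from $\mathbb Z_p^\ell$. The problem $\mathrm{LWE}(\ell,\alpha)$ is to distinguish independent samples
$$(c,\ \langle t,c\rangle/p+e \bmod 1),\qquad c\sim \mathrm{Unif}(\mathbb Z_p^\ell),\quad e\sim N(0,\alpha^2),$$
from uniform samples. We use the standard polynomial and subexponential assumptions.

- **(P)** For every constant $a\ge1$ and $\alpha=\ell^{-a}$, circuits of size $\mathrm{poly}(\ell)$ have advantage $\ell^{-\omega(1)}$.
- **(S)** For some $\nu\in(0,1)$, all large $\ell$ and $\alpha=2^{-\ell^\nu}$, circuits of size $2^{\ell^\nu}$ have advantage at most $2^{-\ell^\nu}$.

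Assumption (P) follows from the worst-case hardness, for quantum circuits, of approximating standard lattice problems within polynomial factors [14, 15].

For independent standard normals $Z,Z'$, define
$$F(q)=\mathbb E\big[Z^2\operatorname{sech}(\sqrt q\,ZZ')\big].$$
Lemma 5 shows that $F(q)=\sqrt{1-q}$ has a unique root $q_*\in(0,1)$. Numerically, $q_*\approx0.48$.

**Theorem 1 (phase retrieval).** Assume (P), and let $d^{-C}\le\sigma\le1$ for any constant $C$.

**(a)** If $n\le d+d/(20\log d)$, every efficient estimator satisfies
$$\mathbb P\big(\operatorname{dist}(\hat\beta,\beta)\le 1/100\big)\to0.$$

**(b)** For every $\eta>0$ there is $c>0$, independent of $C$, such that for $n\le d+cd/\log d$ every efficient estimator satisfies
$$\limsup_{d\to\infty}\mathbb E\langle\hat\beta,\beta\rangle^2\le q_*+\eta.$$

Under (S), both statements hold for $\exp(-d^{\nu/4})\le\sigma\le1$.

**(c)** Unconditionally, if $c>0$ is fixed, $n=d+\lfloor cd/\log d\rfloor$ and $\sigma\le d^{-2-2/c}$, then least squares satisfies $\operatorname{dist}(\hat\beta,\beta)\to0$ in probability.

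Parts (a) and (c) answer the question: under (P), a hard phase exists. The constant in (b) is the value reached by the state evolution of AMP (Section 6.1). Thus AMP's performance is essentially optimal among all efficient algorithms, in a regime where exhaustive search achieves correlation $1$.

Under (P), parts (a) and (b) also hold for two related models.

- For the symmetric mixture of two linear regressions, multiply each $y_i$ by an independent random sign.
- For intensity measurements $(X\beta)_i^2+\sigma w_i$, take data from (1) at noise $\sigma/d$, square them, and add fresh noise of level $\sigma$. The total variation error is $o(1)$.

**Theorem 2 (sparse regression).** Let $s\in\{0,1\}^N$ be uniform with $k$ ones. Observe a standard Gaussian matrix $G\in\mathbb R^{m\times N}$ and $y=Gs+\sigma w$, where $N^{-C}\le\sigma\le1$. Fix $\rho\in(0,1]$. Every efficiently computed $k$-set $\hat S$ satisfies
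$$\mathbb P\big(|\hat S\cap\operatorname{supp}s|\ge\rho k\big)\to0$$
in each of the following cases.

**(a)** (P) holds, $k=\lfloor N^a\rfloor$ with $0<a<1$, and $m\le Kk$ for a constant $K<2\rho(1-a)/a$.

**(b)** (S) holds, $(\log N)^{2+2/\nu}\le k\le\sqrt N$, and $m=o(k\log N/\log k)$.

In contrast, if $3k\le m\le N$ and $\sigma\le N^{-3}$, rounding the best $k$-sparse least-squares fit recovers $s$ whp.

Hence no constant multiple of $k$ Gaussian measurements suffices for efficient noise-tolerant recovery at all polynomial sparsities. For polylogarithmic $k$ in the range of (b), the Lasso's $O(k\log N)$ measurements are optimal up to a factor $O(\log\log N)$.

**Scope.** The hard window proved here has width $\Theta(d/\log d)$. Hardness throughout the conjectured range, up to about $1.13d$, remains open.

### The idea and its sources

Gao and Wang [16] eliminate a dense regression vector by multiplying by a matrix $A^\top$ with $A^\top X=0$. What remains is a smaller linear model in the structured unknown.

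In phase retrieval, the structured unknown is the vector of missing signs. Split $X$ into a square block $X_1$ and $m=n-d$ further rows $G$, and take $A^\top=(-GX_1^{-1},\ I_m)$. The identity $A^\top X\beta=0$ becomes
$$G\beta=Ws,\qquad W=GX_1^{-1}\operatorname{diag}|X_1\beta|,\qquad s=\operatorname{sign}(X_1\beta). \tag{2}$$

We use (2) backwards: we choose the sketch $W$, hide an LWE matrix in its low-order digits, and solve for $G$. Since $s$ is integral, $Ws$ then has a short description, and the extra samples reveal little about $\beta$.

Replacing a uniform matrix by a "lossy" LWE matrix is an idea of Goldwasser, Kalai, Peikert and Vaikuntanathan [17]. Micciancio and Peikert [18] used lossiness to obtain a window of the same order for modular LWE with binary errors. Lifting uniform residues to Gaussians is standard; see [19].

## 3. A simulation lemma

Call $(\ell,\alpha)$ *secure at scale $N$* if circuits of size $\mathrm{poly}(N)$ have advantage $N^{-\omega(1)}$ against $\mathrm{LWE}(\ell,\alpha)$. Write $s_{\min}$ for the least singular value.

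**Lemma 3.** Let $m\le N$, $0<\gamma\le1\le R$ and $0<\sigma\le1$. Let $(\ell,\alpha)$ be secure at scale $N$, with $\alpha\le\sigma/N^2$.

Let $(D,s)$ be efficiently samplable, with $s\in\{-1,0,1\}^N$. Let $M$ be an $N\times N$ matrix, efficiently computable from $D$, such that whp
$$s_{\min}(M)\ge\gamma,\qquad\|Ms\|\le R.$$
Let $y=\varphi(GMs)+\sigma w$, where $G\in\mathbb R^{m\times N}$ and $w$ are fresh standard Gaussians, and $\varphi$ is the identity or the coordinatewise absolute value.

For every efficient algorithm $\mathcal A$ and efficient $[0,1]$-valued score $\mathcal V$, there exist a function $g$, a random variable $\omega$ independent of $(D,s)$, and a random variable $J$ with at most
$$p^\ell\,(9R\gamma^{-1}\log N)^m$$
possible values, such that
$$\mathbb E\,\mathcal V(\mathcal A(D,G,y),D,s)=\mathbb E\,\mathcal V(g(D,\omega,J),D,s)+o(1).$$

*Proof.* Put $\theta=\gamma/\sqrt{\log N}$. Given $U\in[0,1)^{m\times N}$, run the following efficient experiment.

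1. Sample $(D,s)$. Abort if $s_{\min}(M)<\gamma$, which has probability $o(1)$.
2. Sample $W^0$ with independent rows $N(0,M^\top M-\gamma^2I)$.
3. Sample each $W^1_{ij}$ independently from the coset $\theta U_{ij}-W^0_{ij}+\theta\mathbb Z$, with weights proportional to the $N(0,\gamma^2)$ density $f$.
4. Set $W=W^0+W^1$, $G=WM^{-1}$ and $y=\varphi(Ws)+\sigma w$. Run $\mathcal A$ and compute its score.

By construction, $W/\theta\equiv U\pmod1$.

*Uniform $U$.* Given $(D,s,W^0)$, the cosets in step 3 are independent and uniform. Each $W^1_{ij}$ therefore has density
$$\frac{f(x)}{\theta\sum_{j\in\mathbb Z}f(x+j\theta)}.$$
By Poisson summation, the denominator equals
$$1+2\sum_{j\ge1}e^{-2\pi^2j^2\gamma^2/\theta^2}\cos(2\pi jx/\theta)=1+O(N^{-19}).$$
Up to total variation $O(N^{-17})$, the rows of $W$ are thus independent $N(0,M^\top M)$ given $(D,s)$. Equivalently, $G$ is standard Gaussian and independent of $(D,s)$. So the experiment reproduces the true expected score up to $o(1)$. A Gaussian tail bound also gives, whp,
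$$\|Ws\|_\infty\le2R\sqrt{\log N}. \tag{3}$$

*Lossy $U$.* Now take $U=BC/p+E\bmod1$. Here $B\in\{0,\dots,p-1\}^{m\times\ell}$ and $C\in\{0,\dots,p-1\}^{\ell\times N}$ are uniform, and $E$ has independent $N(0,\alpha^2)$ entries.

Each row of $U$ consists of $N$ LWE samples with its own secret. Replacing the rows one at a time shows that efficient tests distinguish $U$ from uniform with advantage at most $mN^{-\omega(1)}$. Hence the expected score changes by $o(1)$. The event (3) is efficiently testable within the experiment, so it still holds whp.

Let $t=Cs\bmod p$, and let $\{\cdot\}$ denote the fractional part. Both $s$ and $W/\theta-BC/p-E$ are integral, so
$$Ws=\theta\big(j+\{Bt/p\}+Es\big)\qquad\text{for some }j\in\mathbb Z^m.$$
We have $\mathbb E\|Es\|\le\alpha\sqrt{mN}\le\sigma/N$. With (3), this gives $\|j\|_\infty\le2R\gamma^{-1}\log N+2$ whp. Set $J=(t,j)$ when this bound holds, and $J=(0,0)$ otherwise. The number of values of $J$ is as claimed.

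Replace $y$ by
$$y'=\varphi\big(\theta(j+\{Bt/p\})\big)+\sigma w.$$
Conditionally on everything except $w$, the total variation distance between $y$ and $y'$ is at most $\theta\|Es\|/\sigma$, because $\varphi$ is 1-Lipschitz. This has expectation $o(1)$.

Let $\omega$ consist of $B,C,E,w$ and the random tapes of steps 2 and 3 and of $\mathcal A$. It is independent of $(D,s)$. The matrix $G$ is a function of $(D,\omega)$, and whp $y'$ is determined by $(\omega,J)$. Take $g=\mathcal A(D,G,y')$. ∎

## 4. From phase retrieval to a square system

Let $X_1$ be a $d\times d$ standard Gaussian matrix, and independently let $b\sim N(0,I_d/d)$. Put
$$\beta=b/\|b\|,\qquad z=X_1b,\qquad u=|z|,\qquad s=\operatorname{sign}z.$$

A *$\kappa$-advised estimator* is a unit vector $g(X_1,u,\omega,J)$. Here $\omega$ is independent of $(X_1,b)$, and $J$ is any random variable taking values in a fixed set of size at most $e^{\kappa d}$. The advice $J$ may depend on $b$, and $g$ need not be efficient.

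**Proposition 4.** Assume either set of hypotheses for the lower bounds in Theorem 1. Let $n\le d+cd/\log d$ and $\kappa>3c/2$. For each of the scores $\mathbf 1\{\operatorname{dist}(\hat\beta,\beta)\le1/100\}$ and $\langle\hat\beta,\beta\rangle^2$, the expected score of any efficient estimator is matched up to $o(1)$ by a $\kappa$-advised estimator.

*Proof.* An estimator can ignore samples, so assume $m=n-d=\lfloor cd/\log d\rfloor$.

Let $r$ be $\min(\|b\|,2)$ rounded up to a multiple of $\sigma/d$. It has at most $3d/\sigma$ possible values. Whp $\|\beta-b/r\|\le2\sigma/d$, so $\|X(\beta-b/r)\|=o(\sigma)$. We may therefore replace $\beta$ by $b/r$ in (1), at a total variation cost of $o(1)$.

Following (2), set
$$D=(X_1,u,r),\qquad M=r^{-1}X_1^{-1}\operatorname{diag}(u).$$
Then $Ms=b/r$. The first $d$ observations can be generated from $D$ by adding noise to $u/r$. The remaining observations are $|GMs|+\sigma w$. The scores are efficiently computable because $(D,s)$ determines $b$.

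Whp $r\|X_1\|\le3\sqrt d$ and $\min_i u_i\ge3/(d\log d)$. Thus whp
$$s_{\min}(M)\ge\gamma:=d^{-3/2}/\log d,\qquad\|Ms\|\le1.$$

Take $N=d$ and $\ell=\lfloor d^{1/3}\rfloor$. Under (P), choose $\alpha=\ell^{-a}$ with $a$ large enough that $\alpha\le\sigma/d^2$. Under (S), $\alpha=2^{-\ell^\nu}$ satisfies the same inequality for large $d$. In both cases $(\ell,\alpha)$ is secure at scale $d$, and $\ell\log p=o(d)$.

Apply Lemma 3 and include $r$ in the advice. The logarithm of the number of advice values is at most
$$\ell\log p+m\log(9d^{3/2}\log^2d)+\log(3d/\sigma)=(3c/2+o(1))d.\qquad∎$$

For the next two sections, write $X$ for the square matrix $X_1$. We use the standard facts that $\|X\|=(2+o(1))\sqrt d$ whp and
$$\tfrac1d\log\det(XX^\top/d)\to-1\quad\text{in probability and in mean}. \tag{4}$$
The latter holds because $\det(XX^\top)$ is a product of independent $\chi^2_1,\dots,\chi^2_d$ variables.

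## 5. Proof of Theorem 1(a)

For $c=1/20$ we have $3c/2<0.08$. By Proposition 4, it suffices to treat a $0.08$-advised estimator $g$.

**Success puts $s$ in a short list.** Suppose $\|v-\beta\|\le1/100$, and let $T$ be the set of coordinates where $\operatorname{sign}(Xv)$ differs from $s$. On a high-probability event not depending on $v$,
$$\sum_{i\in T}u_i^2\le\|X(v-b)\|^2\le0.00041\,d.$$
The number of sets $T$ with $\sum_{i\in T}u_i^2\le0.00041\,d$ is at most
$$e^{84\cdot0.00041\,d}\prod_i\big(1+e^{-84u_i^2}\big)\le\exp\Big(0.03444\,d+\sum_ie^{-84u_i^2}\Big).$$
Given $b$, the $z_i$ are independent $N(0,\|b\|^2)$, and $\mathbb Ee^{-84Z^2}=1/13$. So this count is at most $e^{0.1115d}$ whp.

For each advice value $j$ and each $v=\pm g(X,u,\omega,j)$, list all sign vectors obtained by flipping such a set $T$ in $\operatorname{sign}(Xv)$. Call the resulting list $L(X,u,\omega)$, and replace it by the empty list if its size exceeds $e^{0.192d}$. Outside an event of probability $o(1)$, success implies $s\in L$.

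**No short list contains $s$.** Let $\mathbb Q$ be the law under which $z\sim N(0,I_d)$ is independent of $(X,\omega)$. Under $\mathbb Q$, the vector $s$ is uniform and independent of $(X,u,\omega)$. Hence $\mathbb Q(s\in L)\le e^{0.192d}2^{-d}$.

The true law $\mathbb P$ of $(X,z,\omega)$ has density ratio
$$\frac{d\mathbb P}{d\mathbb Q}=\det(XX^\top/d)^{-1/2}\exp\Big(\frac{\|z\|^2-d\|b\|^2}{2}\Big),\qquad b=X^{-1}z.$$
By (4), this ratio is at most $e^{0.5005d}$ whp under $\mathbb P$. Since $\log2>0.693$,
$$\mathbb P(s\in L)\le o(1)+e^{0.6925d}\,2^{-d}\to0.\qquad∎$$

## 6. Proof of Theorem 1(b)

We show that a weak Gaussian observation of $b$ still carries substantial information given $(X,u)$. Short advice cannot remove that information, whereas an accurate estimator would. Write $h$ for differential entropy and $H$ for discrete entropy.

### 6.1 The scalar potential

Let $(Z,V)$ be standard normals with correlation $\sqrt q$, and let $Z'$ be an independent standard normal. Define
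$$a_\Delta(q)=h\big(|Z|+\sqrt\Delta Z'\mid V\big),\qquad \Phi(q)=a_0(q)-\tfrac12\log(1-q)-\tfrac q2\quad(0\le q<1).$$
Adding independent noise increases entropy, so $a_\Delta\ge a_0$. By data processing, $a_\Delta$ is non-increasing in $q$.

**Lemma 5.** The equation $F(q)=\sqrt{1-q}$ has a unique root $q_*$ in $(0,1)$. The function $\Phi$ strictly decreases on $[0,q_*]$ and strictly increases on $[q_*,1)$.

*Proof.* Put $\psi(q)=H(\operatorname{sign}Z\mid |Z|,V)$. Since $a_0(q)=h(Z\mid V)-\psi(q)$,
$$\Phi(q)=\tfrac12\log(2\pi e)-\psi(q)-q/2.$$
Given $|Z|$, the variable $V$ is a Gaussian observation of the sign with signal-to-noise ratio $xZ^2$, where $x=q/(1-q)$.

For a uniform sign $S$, the observation $aS+Z'$ has density $e^{-a^2/2}\cosh(ay)$ relative to the standard normal law. The posterior variance of $S$ is $\operatorname{sech}^2(ay)$. Its minimum mean squared error is therefore $e^{-a^2/2}\,\mathbb E\operatorname{sech}(aZ')$.

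The derivative of mutual information in the signal-to-noise ratio is half this error [20]. Rescaling $Z$ gives
$$\frac{d\psi}{dx}=-\tfrac12\mathbb E\big[Z^2e^{-xZ^2/2}\operatorname{sech}(\sqrt xZZ')\big]=-\tfrac12(1-q)^{3/2}F(q).$$
As $dx/dq=(1-q)^{-2}$,
$$\Phi'(q)=\frac12\Big(\frac{F(q)}{\sqrt{1-q}}-1\Big). \tag{5}$$

The product formula
$$\operatorname{sech}\sqrt t=\prod_{j\ge1}\Big(1+\frac{4t}{(2j-1)^2\pi^2}\Big)^{-1}$$
shows that $\operatorname{sech}\sqrt t$ is log-convex, so $F$ is convex. Thus $F(q)-\sqrt{1-q}$ is strictly convex. It vanishes at $0$, has derivative $-\frac32+\frac12<0$ there, and is positive at $1$. It therefore has exactly one root in $(0,1)$, and (5) finishes the proof. ∎

**Relation to AMP.** This remark is not used in the proofs. Mondelli and Venkataramanan [2, §3] establish state evolution for spectrally initialized AMP. At $n/d=1$ and zero noise, their Bayes-optimal recursion for the squared correlation is
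$$\frac{q_{t+1}}{1-q_{t+1}}=\frac{1-q_t-\mathbb E\operatorname{Var}(Z\mid|Z|,V)}{(1-q_t)^2}=\frac{q_t}{1-q_t}-2\Phi'(q_t).$$
The spectral start has $q_0>0$, because $n/d>1/2$. By Lemma 5, the recursion passes every level below $q_*$ after finitely many steps.

### 6.2 The information left in the square system

Fix $\lambda>0$, and let $Y=\sqrt{\lambda d}\,b+\xi$, where $\xi\sim N(0,I_d)$ is independent of everything else.

**Lemma 6.**
$$\liminf_{d\to\infty}\frac1dI(b;Y\mid X,u)\ge\inf_{0\le q<1}\Big\{\Phi(q)+\frac\lambda2(1-q)\Big\}-\Phi(q_*).$$

We use the following case of the free entropy theorem of Barbier, Krzakala, Macris, Miolane and Zdeborová [1, Theorem 1]. Let $x$ have independent $N(\tau,v)$ entries, and put
$$\mathcal H_d(\tau,v)=h\big(|Xx|/\sqrt d+\sqrt\Delta w\mid X\big).$$
For fixed $\Delta>0$, $v>0$ and $\tau^2+v=1$,
$$\lim_{d\to\infty}\frac{\mathcal H_d(\tau,v)}d=\inf_{q\in[0,1]}\sup_{r\ge0}\Big\{a_\Delta(q)+\tfrac12\log(1+vr)-\tfrac r2(1-q)\Big\}. \tag{6}$$
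In their notation, $\psi_{P_0}(r)=r/2-\frac12\log(1+vr)$ and $\Psi_{P_{\rm out}}=-a_\Delta$.

*Proof of Lemma 6.* Since $u$ is a function of $(X,b)$, the chain rule gives
$$I(b;Y\mid X,u)=\tfrac d2\log(1+\lambda)+h(u\mid X,Y)-h(u\mid X). \tag{7}$$
Write $u_\Delta=u+\sqrt\Delta w$ and $v=1/(1+\lambda)$.

*Step 1: removing noise.* Let $\mathcal G$ be side information such that $w$ is independent of $(z,\mathcal G)$. Put $w'_i=s_iw_i$ and $z_\Delta=z+\sqrt\Delta w'$. Then $w'$ is also standard Gaussian and independent of $(z,\mathcal G)$. Hence
$$\begin{aligned}
h(u_\Delta\mid\mathcal G)-h(u\mid\mathcal G)&=I(w;u_\Delta\mid\mathcal G)\\
&\le I(w;u_\Delta\mid s,\mathcal G)=I(w';z_\Delta,s\mid\mathcal G)\\
&\le h(z_\Delta\mid\mathcal G)-h(z\mid\mathcal G)+H(s\mid z_\Delta).
\end{aligned} \tag{8}$$
In one dimension, the same inequality shows that $a_\Delta(q_*)\to a_0(q_*)$ as $\Delta\to0$.

Take $\mathcal G=(X,Y)$. Conditionally, $z$ is Gaussian with covariance $vXX^\top/d$. By (4) and the Marchenko–Pastur theorem,
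$$\frac{h(z_\Delta\mid X,Y)-h(z\mid X,Y)}d\to\frac12\Big(\int\log(t+\Delta/v)\,d\mathrm{MP}(t)+1\Big).$$
This tends to $0$ as $\Delta\to0$, since $\int\log t\,d\mathrm{MP}(t)=-1$.

Also, $H(s\mid z_\Delta)/d$ is at most the binary entropy of $\mathbb P(\operatorname{sign}z_{\Delta,1}\ne s_1)$. Since $z_1$ converges in law to $N(0,1)$, this vanishes as $d\to\infty$ and then $\Delta\to0$. Therefore
$$\lim_{\Delta\to0}\limsup_{d\to\infty}\frac{h(u_\Delta\mid X,Y)-h(u\mid X,Y)}d=0. \tag{9}$$

*Step 2: an upper bound on $h(u\mid X)$.* We have $h(u\mid X)\le\mathcal H_d(0,1)$. Apply (6) with prior variance $1$ and choose $q=q_*$. The supremum is attained at $1+r=1/(1-q_*)$, where it equals $a_\Delta(q_*)-\frac12\log(1-q_*)-q_*/2$. Letting $\Delta\to0$ gives
$$\limsup_{d\to\infty} h(u\mid X)/d\le\Phi(q_*). \tag{10}$$

*Step 3: a lower bound on $h(u\mid X,Y)$.* Given $Y$, the vector $\sqrt d\,b$ has law $N(\mu,vI)$, where $\mu=v\sqrt\lambda\,Y$. Rotating $\mu$ onto the all-ones direction and using the rotation invariance of $X$ gives
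$$h(u_\Delta\mid X,Y)=\mathbb E\,\mathcal H_d(\|\mu\|/\sqrt d,\ v).$$
Moreover, $\|\mu\|/\sqrt d\to\sqrt{1-v}$ in $L^1$.

The function $\mathcal H_d(\cdot,v)/d$ is $\Delta^{-1/2}$-Lipschitz. To see this, write $x=\tau\mathbf 1+\sqrt v\,x'$, and let $y_\tau$ be the observation, with density $f_\tau$ given $X$. Then
$$\partial_\tau\mathcal H_d=-\mathbb E\langle\nabla\log f_\tau(y_\tau),\partial_\tau y_\tau\rangle.$$
The score is $\nabla\log f_\tau(y_\tau)=-\mathbb E[w\mid X,y_\tau]/\sqrt\Delta$, so its mean squared norm is at most $d/\Delta$. Also $\mathbb E\|\partial_\tau y_\tau\|^2=\mathbb E\|X\mathbf 1\|^2/d=d$. Cauchy–Schwarz proves the claim.

Consequently, $h(u_\Delta\mid X,Y)/d$ converges to the right side of (6). We bound that expression from below in three cases.

- For $1-v\le q<1$, choose $r=1/(1-q)-1/v\ge0$. Using $a_\Delta\ge a_0$, the expression in braces is at least
$$\Phi(q)+\tfrac\lambda2(1-q)-\tfrac12\log(1+\lambda).$$
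- For $q<1-v$, choose $r=0$. The value is $a_\Delta(q)\ge a_\Delta(1-v)$, which is covered by the first case at $q=1-v$.
- For $q=1$, the supremum is infinite.

Together with (9), this gives
$$\liminf_{d\to\infty}\frac{h(u\mid X,Y)}d+\tfrac12\log(1+\lambda)\ge\inf_{0\le q<1}\Big\{\Phi(q)+\tfrac\lambda2(1-q)\Big\}.$$
Substitute this and (10) into (7). ∎

### 6.3 Completing the proof

We may assume $\eta<1-q_*$. Split the infimum in Lemma 6 at $q_*+\eta/2$. By Lemma 5, the lower bound in Lemma 6 is at least
$$\min\Big\{\tfrac\lambda2(1-q_*-\eta/2),\ \ \Phi(q_*+\eta/2)-\Phi(q_*)\Big\}.$$
The second term is positive. Fix $\lambda>0$ small enough that the first term is the minimum, and put $\kappa=\lambda\eta/4$.

Let $\hat\beta$ be $\kappa$-advised. Let $\hat\rho$ be $\langle\hat\beta,\beta\rangle$ rounded to a multiple of $1/d$, and put $\mathcal F=(X,u,\omega,J,\hat\rho)$. The variable $\omega$ is independent of $(X,b,\xi)$. Conditioning on a discrete variable lowers differential entropy by at most that variable's entropy. Hence
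$$h(Y\mid\mathcal F)-h(\xi)\ge I(b;Y\mid X,u)-\kappa d-\log(2d+1)\ge\frac{\lambda d}2\big(1-q_*-\eta-o(1)\big).$$

On the other hand, $\hat\rho\hat\beta$ is determined by $\mathcal F$. Gaussians maximize entropy for a given second moment, so
$$h(Y\mid\mathcal F)-h(\xi)\le\frac d2\log\big(1+\lambda\mathbb E\|b-\hat\rho\hat\beta\|^2\big)\le\frac{\lambda d}2\big(1-\mathbb E\langle\hat\beta,\beta\rangle^2+o(1)\big).$$
The last step uses $\mathbb E\|b-\beta\|^2\to0$.

Comparing the two bounds gives $\limsup\mathbb E\langle\hat\beta,\beta\rangle^2\le q_*+\eta$. Proposition 4 with $c=\kappa/2$ transfers this to efficient estimators. ∎

## 7. Proof of Theorem 1(c)

Here we use the complementary sketch in the forward direction. Let $X$ again be the full $n\times d$ design. Put $z=X\beta$ and $m=n-d$, and let $P$ project orthogonally onto $\ker X^\top$. Given $z$, this kernel is a uniformly random $m$-dimensional subspace of $z^\perp$.

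For a fixed unit vector $v\in z^\perp$, the variable $\|Pv\|^2$ has a Beta distribution. The standard lower tail bound [21, Lemma 2.2] gives
$$\mathbb P(\|Pv\|\le t\mid z)\le(ent^2/m)^{m/2}.$$
Take $t=\sqrt{m/(en)}\,4^{-n/m}$, so that the right side is $4^{-n}$. By a union bound, whp all $2^n$ diagonal sign matrices $\Sigma$ satisfy
$$\|P\Sigma z\|\ge t\,\|\mathrm{proj}_{z^\perp}\Sigma z\|\ge\frac t{\sqrt2}\min_\pm\|\Sigma z\pm z\|. \tag{11}$$
The second inequality uses $\|\Sigma z\|=\|z\|$.

Let $\hat\beta$ minimize $\big\||Xv|-y\big\|$ over unit vectors $v$, and put $\delta=2\sigma\|w\|$. Then $\big\||X\hat\beta|-|z|\big\|\le\delta$, so $\|X\hat\beta-\Sigma z\|\le\delta$ for some $\Sigma$. Since $PX=0$, we get $\|P\Sigma z\|\le\delta$. Now (11) yields
$$\min_\pm\|X(\hat\beta\pm\beta)\|\le3\delta/t.$$
Whp $s_{\min}(X)\ge s_{\min}(X_1)\ge1/d$ [22], and $\delta=O(\sigma\sqrt d)$. Also $1/t=d^{(\log4)/c+o(1)}$. Thus whp
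$$\operatorname{dist}(\hat\beta,\beta)\le\sigma\,d^{\,3/2+(\log4)/c+o(1)}\to0.\qquad∎$$

## 8. Proof of Theorem 2

Apply Lemma 3 with $D$ empty, $M=I$, $\gamma=1$, $R=\sqrt k$ and $\varphi$ the identity. A fixed $k$-set meets $\operatorname{supp}s$ in at least $\rho k$ points with probability at most $2^k(k/N)^{\rho k}$. Condition on $\omega$ and take a union bound over the values of $J$. The success probability is at most
$$o(1)+\exp\Big(\ell\log p+m\log(9\sqrt k\log N)+k\log2-\rho k\log(N/k)\Big). \tag{12}$$

In case (a), take $\ell=\lfloor\sqrt k\rfloor$, and take $\alpha\le\sigma/N^2$ to be a fixed negative power of $\ell$. This pair is secure at scale $N$, and $\ell\log p=o(k)$. The exponent in (12) is at most
$$k\log N\,\big(Ka/2-\rho(1-a)+o(1)\big)\to-\infty.$$

In case (b), take $\ell=\lceil(\log N)^{2/\nu}\rceil$ and $\alpha=2^{-\ell^\nu}=N^{-\omega(1)}$. This pair is secure at scale $N$, and $\ell\log p=O(k)$. Since $\log(9\sqrt k\log N)=O(\log k)$, the exponent is at most $-(\rho/2-o(1))k\log N$.

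For the positive statement, use the first $3k$ rows of $G$. The distance from one column to the span of $2k-1$ others has law $\chi_{k+1}$. It is at most $N^{-2}$ with probability at most $N^{-2k-2}$. There are at most $N^{2k}$ such choices, so whp
$$\|Gv\|\ge N^{-2}\|v\|_\infty\qquad\text{for every $2k$-sparse }v.$$
Hence every $k$-sparse $\hat s$ with $\|G(\hat s-s)\|<N^{-2}/2$ rounds to $s$. The best $k$-sparse fit qualifies whp, because its prediction error is at most $2\sigma\|w\|=O(N^{-5/2})$. ∎

In particular, when $m\ge3k$ in cases (a) and (b), no efficient algorithm can find *any* $k$-sparse vector with prediction error below $N^{-2}/2$. This proves average-case hardness of the problem studied in [11] for i.i.d. Gaussian design in the identifiable regime.
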